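\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}

\title{From the branching random walk to the lattice:\\ polynomial fluctuations of the ground state in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum has fluctuations of order one in the random energy model, in the branching random walk, and in the tree models that interpolate between them. These are mean-field versions of the ground state of a directed polymer, and it is an old question whether their behaviour persists on $\Z^d$ for large $d$. We prove that it does not. In every dimension, for any weight law with an almost everywhere continuous density, the ground state energy of a directed polymer of length $n$ has variance at least $n^{c/d^2}$ for large $n$, where $c>0$ is universal. Under an exponential moment condition, the same holds for undirected first-passage percolation on $\Z^d$, $d\ge2$, in every direction. The fluctuation exponent of these models is therefore positive in all dimensions. No assumption on the limit shape is made.
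\end{abstract}

\section{Introduction}

Derrida's random energy model (REM) \cite{De} consists of $2^n$ independent Gaussian energies of variance $n$. Their maximum stays within a distance of order one from a deterministic value. The same is true for the branching random walk (BRW) \cite{AR}, whose centred maximum and extremal process converge in law \cite{Ai,Ma}. Kistler and Schmidt \cite{KS}, and then Belloum \cite{Be}, connected the two models by trees with a growing number of levels. Along this interpolation the logarithmic correction changes, and at the BRW end a decoration appears. The fluctuations remain of order one throughout.

Much of the interest in these trees comes from directed polymers. Derrida and Spohn \cite{DS} studied the BRW as the mean-field polymer. Cook and Derrida used trees to expand the lattice model in powers of $1/d$ \cite{CD1}, and generalized random energy models to compute finite-size corrections \cite{CD2}. The question behind this programme is whether the tree describes the lattice in some finite dimension. Write $n^{\chi}$ for the size of the fluctuations of the maximal energy of a path of length $n$. Then $\chi=1/3$ in solvable planar models \cite{Jo}, and $\chi=0$ on the tree. A dimension from which on $\chi=0$ is called an upper critical dimension for the Kardar--Parisi--Zhang class \cite{KPZ}. Some physical arguments predict that it exists and is at most four \cite{LK,CM}. Other arguments, and simulations, point against this \cite{CGMMP,MPPR}.

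The rigorous lower bounds known to us are the following, mostly for first-passage percolation. In any dimension the variance is bounded below by a positive constant \cite{Ke}. In the plane, Pemantle and Peres \cite{PP} and Newman and Piza \cite{NP} obtained a lower bound of order $\log n$ for the variance. Anti-concentration at scale $\sqrt{\log n}$ was proved for general weights in \cite{Ch,DHHX,BC}, the last of which also treats directed models. Polynomial bounds in the plane follow from curvature of the limit shape \cite{NP}. They rest on an inequality of Wehr and Aizenman \cite{WA} whose expected form gives nothing in higher dimensions. Nakajima \cite{Na} proved divergence of the non-random correction to the mean in all dimensions. Whether the variance diverges in dimension three and above is a standard open problem, see \cite[Chapter 3]{ADH}, and we know of no earlier solution.

In this article we prove that $\chi\ge c/d^2$ for every $d$, for both the directed and the undirected model. In particular, neither has an upper critical dimension in the above sense.

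\section{Notation and main result}

All weights are independent and identically distributed. We assume that
\begin{equation}\label{density}
\text{their law has a density which is continuous at Lebesgue-almost every point.}
\end{equation}
Gaussian, exponential and uniform weights are examples. We write $|x|$ for the $\ell^1$ norm, and work in one of two settings.

\medskip
$(\mathbf H_1)$ \emph{The directed polymer at zero temperature.} Let $d\ge1$ and fix a finite set of steps $\mathcal S\subset\Z^d$. Every site $(i,x)$, with $i\ge1$ and $x\in\Z^d$, carries a weight $\omega_{(i,x)}$. A path $x_0=0,x_1,\dots,x_n$ is admissible if its steps belong to $\mathcal S$ and $x_n\in D$. Here $D\subset\Z^d$ is any deterministic set for which an admissible path exists. We set
\[
M=\max_{\text{admissible paths}}\ \sum_{i=1}^n\omega_{(i,x_i)}.
\]
This covers point-to-point and point-to-hyperplane last-passage percolation.

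\medskip
$(\mathbf H_2)$ \emph{First-passage percolation.} Let $d\ge2$. Every edge $e$ of $\Z^d$ carries a time $t_e\ge0$, and $\E(e^{\lambda t_e})<\infty$ for some $\lambda>0$. Let $T(0,z)$ be the least total time of a path from $0$ to $z$. We call the edges sites, call the self-avoiding paths from $0$ to $z$ admissible, and set
\[
\omega_e=-t_e,\qquad M=-T(0,z),\qquad n=\big\lfloor \E(T(0,z))/\E(t_e)\big\rfloor.
\]
It is classical that $c|z|\le \E(T(0,z))\le\E(t_e)|z|$, so $n$ is of order $|z|$. Moreover, any two points are almost surely joined by a unique optimal path. See \cite{ADH} for these facts.

\begin{theorem}\label{main}
There is a universal constant $c_*>0$ with the following property. Assume \eqref{density} and either $(\mathbf H_1)$ or $(\mathbf H_2)$. Then, for every $\eta\in(0,1)$,
\[
\limsup_{n\to\infty}\ \sup_{x\in\R}\ \PP\Big(x\le M\le x+n^{c_*\eta^6/d^2}\Big)\le\eta,
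\]
uniformly in the target $D$ or $z$.
\end{theorem}

For $\eta=1/2$ and large $n$, an interval of length $n^{c_*/(64d^2)}$ has probability at most $2/3$. This gives the following consequence.

\begin{corollary}
Under the same assumptions, no centring makes $M$ tight. For $n$, respectively $|z|$, large enough,
\[
\Var(M)\ge n^{c_*/(64d^2)}\quad\text{under }(\mathbf H_1),\qquad
\Var(T(0,z))\ge|z|^{c_*/(64d^2)}\quad\text{under }(\mathbf H_2).
\]
\end{corollary}

\begin{remark}
Under $(\mathbf H_1)$ the proof uses only that the degrees are bounded and that polynomially many sites can be reached. The second property is the one that fails for the BRW. Our constant $c_*$ is very small, and the order $d^{-2}$ is probably not optimal, since \cite{CGMMP} predicts $d^{-1}$. We do not treat weights with atoms, or positive temperature.
\end{remark}

The model for our argument is the hierarchical lattice of Derrida and Griffiths \cite{DG}. There, putting two pieces in series flattens the tail of the energy by an amount which a bounded number of parallel choices cannot undo. On $\Z^d$ we replace the number of choices by the information gained about the optimal path at one scale. The idea that polynomial growth makes entropy increments small at most scales appears, for random walks, in \cite{BDKY}. Growth of entropy from scale to scale is used for self-similar measures in \cite{Ho}. The monotone coupling of Lemma \ref{mono} is a familiar tool for gradient fields, see \cite{Sh}.

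Constants $C,c,C_1,C_2$ may depend on $d$, $\mathcal S$ and the weight law, but not on $n$ or the target. Constants written $\mathsf C,\mathsf c$ are universal. Unnumbered constants may vary between occurrences, and $n$ is always large enough. Section \ref{tools} describes the law of the weights on the optimal path. Section \ref{entropy} shows that the entropy of $M$ grows from scale to scale, and ends with the proof of Theorem \ref{main}.

\section{Conditioning on the optimal path and log-concave estimates}\label{tools}

\subsection{Layers and marks}

Let $\gamma$ be the optimal admissible path. We divide the sites into layers $V_1,V_2,\dots$, and mark on every admissible path $\pi$ one site $e_i(\pi)\in V_i$ for each $1\le i\le n$.

Under $(\mathbf H_1)$, the layer $V_i$ consists of the sites $(i,x)$ that can be reached from the origin, and $e_i(\pi)=(i,x_i)$.

Under $(\mathbf H_2)$, let $\phi(x)=\E(T(0,x))/\E(t_e)$. This function changes by at most $1$ along an edge. The layer $V_i$ consists of the edges $\{x,y\}$ with $\min(\phi(x),\phi(y))\in[i-1,i)$. The mark $e_i(\pi)$ is the edge by which $\pi$ first enters $\{\phi\ge i\}$.

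In both cases the marks occur along $\pi$ in the order of their indices. We write $\pi^s$ for the part of $\pi$ up to and including $e_s(\pi)$. It lies in the first $s$ layers and determines the first $s$ marks. Set
\[
W=n^{d+2},\qquad r_0=\lceil n^{2/3}\rceil .
\]

\begin{lemma}\label{layers}
The first $n$ layers contain at most $W$ sites. The path $\gamma^s$ is determined by $e_s(\gamma)$ and the weights in the first $s$ layers. Moreover, there is an event $\mathcal R$ with $\PP(\mathcal R^c)\le e^{-n^{1/11}}$ on which the following hold.
\begin{enumerate}[(i)]
\item If $\pi$ is admissible and $s+r_0\le t\le n$, the optimal path between the endpoints of $\pi^s$ lies in the first $t$ layers.
\item The piece of $\gamma$ spanned by any $r_0$ consecutive marks has at most $C_1r_0$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of sites is $O(n^{d+1})$ in both cases. The path $\gamma^s$ is the best path to its endpoint within the first $s$ layers, which gives the second assertion. Under $(\mathbf H_1)$, (i) and (ii) always hold.

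Assume $(\mathbf H_2)$. We use the concentration inequality
\[
\PP\big(|T(0,x)-\E(T(0,x))|\ge\lambda\sqrt{|x|}\big)\le Ce^{-c\lambda},\qquad x\ne0,\ \lambda\ge0,
\]
which goes back to \cite{Ke} and follows from \cite[Theorem 1.1]{DHS}. Outside an event of probability $Cn^de^{-cn^{1/10}}$,
\begin{equation}\label{conc}
|T(0,x)-\E(t_e)\phi(x)|\le n^{3/5}\quad\text{for all $x$ with }\phi(x)<n+1.
\end{equation}
The endpoint $x$ of $\pi^s$ satisfies $\phi(x)<s+1$. If the optimal path to $x$ left the first $t$ layers, it would visit a point $y$ with $t\le\phi(y)<t+1$. Then $T(0,y)\le T(0,x)$ would contradict \eqref{conc}. This proves (i).

By \eqref{conc}, the piece of $\gamma$ in (ii) has passage time at most $2\E(t_e)r_0$. The probability that some self-avoiding path of $k$ edges from a given point has time at most $k/\beta$ is at most $(2de\,\E(e^{-\beta t_e}))^k$. This is less than $e^{-k}$ for a large fixed $\beta$. Take $k=\lceil2\beta\E(t_e)r_0\rceil$ and sum over the starting points to obtain (ii).
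\end{proof}

\subsection{The law of the marked weights}

By \eqref{density}, the region under the graph of the density differs from its interior by a null set. Up to a null set, it is therefore a countable disjoint union of dyadic squares. Hence the weight law is a countable mixture of uniform laws. We generate the weights by first sampling i.i.d.\ intervals $[\omega_v^-,\omega_v^+]$, called \emph{labels}, and then sampling each $\omega_v$ uniformly in its label.

Write $w_i=\omega_{e_i(\gamma)}$ and $w(B)=\sum_{i\in B}w_i$ for $B\subset\{1,\dots,n\}$. Define
\[
\G_B=\sigma\big(\text{labels},\ \gamma,\ \text{all weights except }(w_i)_{i\in B}\big),\qquad \G=\G_{\{1,\dots,n\}}.
\]
The variable $M-w(B)$ is $\G_B$-measurable. An \emph{interval polytope} is a compact subset of $\R^m$, of positive volume, defined by upper or lower bounds on sums of consecutive coordinates.

\begin{lemma}\label{law}
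Fix an admissible path $\pi$, and write $w_i$ for the weights at its marks. There are numbers $A_I\in[-\infty,\infty)$, indexed by the intervals $I\subset\{1,\dots,n\}$ and depending only on $\pi$ and the other weights, such that $\pi$ is optimal if and only if
\begin{equation}\label{constraints}
w(I)\ge A_I\quad\text{for every interval }I.
\end{equation}
Consequently, given $\G_B$, the marked weights $(w_i)_{i\in B}$ of $\gamma$ are uniformly distributed on an interval polytope.
\end{lemma}

\begin{proof}
We claim that $\pi$ is optimal if and only if no single detour improves it. Necessity is clear.

Under $(\mathbf H_1)$, a detour is an admissible path which differs from $\pi$ at exactly the times of one interval. The energy difference between any admissible path and $\pi$ is a sum of differences due to detours. This gives sufficiency.

Under $(\mathbf H_2)$, a detour joins two vertices $x,y$ of $\pi$ and uses no edge of $\pi$. Let $S(x)$ be the time along $\pi$ from $0$ to $x$. If no detour improves $\pi$, each takes time at least $|S(x)-S(y)|$. Any path from $0$ to $z$ splits into detours and edges of $\pi$, so it takes time at least $S(z)$.

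The marks bypassed by a detour form an interval $I$, possibly empty. The detour fails to improve $\pi$ exactly when $w(I)$ is at least a number determined by the other weights. Let $A_I$ be the supremum of these numbers.

Finally, the optimum is almost surely unique. Thus, on $\{\gamma=\pi\}$, the conditional law in question is a product of uniform laws conditioned on \eqref{constraints}. Each set $I\cap B$ consists of consecutive elements of $B$.
\end{proof}

For an interval $B$ we define its \emph{slack}, computed for the path $\gamma$, by
\[
Y_B=\min_{I\supset B}\big(w(I)-A_I\big)\in[0,\infty].
\]

\subsection{Estimates for interval polytopes}

Linear images of the uniform law on a convex body are log-concave. We use two standard facts about such laws. A log-concave density $f$ on $\R$ with standard deviation $\sigma$ satisfies $\|f\|_\infty\le1/\sigma$ \cite[Lemma 5.5]{LV}. A log-concave density on $\R$ or $\R^2$ with mean zero and identity covariance is bounded by $\mathsf Ce^{-\mathsf c|x|}$ \cite[Theorem 2]{KiS}.

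Write $\Ent(f)=-\int f\log f$. The first fact and the maximality of the Gaussian entropy give
\begin{equation}\label{ent}
\log\sigma\le\Ent(f)\le\log\sigma+3/2 .
\end{equation}
Since the superlevel sets of a log-concave function are intervals, we also have
\begin{equation}\label{shift}
\int\big(f(x)-f(x+u)\big)_+\,dx\le|u|\,\|f\|_\infty .
\end{equation}

\begin{lemma}\label{mono}
Let $y$ be uniform on an interval polytope in $\R^m$, and let $X=y_1+\dots+y_k$ with $k\le m$. Let $u>0$, and suppose that $x$ and $x-u$ are interior to the range of $X$. The law of $y$ given $X=x$ and the law of a copy $\tilde y$ given $\tilde X=x-u$ can be coupled so that
\begin{equation}\label{mono1}
\tilde y_j+\dots+\tilde y_k\le y_j+\dots+y_k\quad\text{for all }j\le k.
\end{equation}
If $k=m$, they can also be coupled so that
\begin{equation}\label{mono2}
\tilde y_j+\dots+\tilde y_m\ge y_j+\dots+y_m-u\quad\text{for all }j\le m.
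\end{equation}
\end{lemma}

\begin{proof}
Introduce heights $S_0,\dots,S_m$ by $S_k=0$ and $S_{j-1}-S_j=y_j$. Then $X=S_0$. The polytope is defined by bounds on differences of heights, so it is closed under the coordinatewise maximum $\vee$ and minimum $\wedge$. The uniform densities $g,\tilde g$ on its sections $\{S_0=x\}$ and $\{S_0=x-u\}$ therefore satisfy
\[
g(S\vee\tilde S)\,\tilde g(S\wedge\tilde S)\ge g(S)\,\tilde g(\tilde S).
\]
By Preston's theorem \cite{Pr}, two probability densities satisfying this inequality admit a coupling with $\tilde S\le S$ coordinatewise. This is \eqref{mono1}. For \eqref{mono2}, apply \eqref{mono1} with the order of the coordinates reversed, and subtract from the totals.
\end{proof}

For a pair $(X,X')$ with a log-concave density on $\R^2$, let $\sigma$ and $\tau$ be the standard deviations of $X+X'$ and of $X$, and let
\begin{equation}\label{rho}
\rho=\max\big(|\mathrm{Corr}(X+X',X)|,\ |\mathrm{Corr}(X+X',X')|\big).
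\end{equation}
We write $\mathrm I(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{corr}
We have $\rho^2\le\mathsf C\big(\mathrm I(X+X';X)+\mathrm I(X+X';X')\big)$. If $\rho\le1/3$, then $\sigma\le3\rho\tau$, and the density $F$ of $(X,X')$ satisfies, for $u>0$,
\begin{equation}\label{tv}
\iint\big(F(x,x')-F(x-u,x'+u)\big)_+\,dx\,dx'\le\mathsf C\rho u/\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $U,U'$ be the standardized versions of $X+X'$ and $X$. Their fourth moments are bounded by a universal constant. Let $g$ be their joint density and $\tilde g$ the product of its marginals. By the Cauchy--Schwarz inequality,
\[
\E(UU')^2=\Big(\iint xx'(g-\tilde g)\Big)^2\le2\big(\E(U^2U'^2)+1\big)\iint\big(\sqrt g-\sqrt{\tilde g}\big)^2 .
\]
The last integral is at most $\iint g\log(g/\tilde g)=\mathrm I(U;U')$. The same argument applies to $X'$, and the first claim follows.

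The standard deviation of $X'$ is at most $\tau+\sigma$. Hence
\[
\sigma^2=\mathrm{Cov}(X+X',X)+\mathrm{Cov}(X+X',X')\le\rho\sigma(2\tau+\sigma),
\]
which gives $\sigma\le3\rho\tau$ when $\rho\le1/3$.

The translation in \eqref{tv} leaves $X+X'$ unchanged. In coordinates where the mean is zero and the covariance is the identity, its length is at most $u/(\tau\sqrt{1-\rho^2})\le4\rho u/\sigma$. Apply \eqref{shift} on each line parallel to it, and integrate over the lines using the exponential bound on the density.
\end{proof}

When $\rho$ is small, the law of $(X,X')$ lies along a thin ridge. The next lemma shows that some constraint linking the two blocks must then be nearly saturated.

\begin{lemma}\label{ridge}
Let $K,K'\subset\R^m$ be interval polytopes, let $A_{jk}\in[-\infty,\infty)$, and set
\[
Z(y,y')=\min_{1\le j,k\le m}\big(y_j+\dots+y_m+y'_1+\dots+y'_k-A_{jk}\big).
\]
Let $(y,y')$ be uniform on $(K\times K')\cap\{Z\ge0\}$, assumed to have positive volume. Put $X=\sum y_j$ and $X'=\sum y'_j$. If $\rho\le1/3$, then
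\[
\PP(Z\ge10\sigma)\le0.06+\mathsf C\rho.
\]
\end{lemma}

\begin{proof}
Under the uniform law on $K\times K'$, let $f_1,f_2$ be the densities of the two totals, taken to vanish outside the interiors of their ranges. Under the same law, let $g_u(x,x')$ be the conditional probability of $\{Z\ge u\}$ given that the totals are $x$ and $x'$. Set
\[
F_u(x,x')=b\,f_1(x)f_2(x')g_u(x,x'),
\]
with $b$ chosen so that $F_0$ is the density of $(X,X')$. Then $F_u\le F_0$ and $\iint F_u=\PP(Z\ge u)$ for $u>0$.

Wherever the terms are defined, the couplings \eqref{mono1} and \eqref{mono2} for $K$ give
\[
g_0(x,x'+u)\ge g_0(x-u,x'+u),\qquad g_0(x-u,x')\ge g_u(x,x').
\]
Multiplying these inequalities, we get
\[
F_0(x,x'+u)\,F_0(x-u,x')\ge F_0(x-u,x'+u)\,F_u(x,x').
\]
The arithmetic mean of the two factors on the left is thus at least the smaller factor on the right. Therefore
\[
\tfrac12\big(F_0(x,x'+u)+F_0(x-u,x')\big)\ge F_u(x,x')-\big(F_0(x,x')-F_0(x-u,x'+u)\big)_+ .
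\]
Integrate over the strip $|x+x'-\E(X+X')|\le u/2$. By Chebyshev's inequality, the left side contributes at most $2\sigma^2/u^2$, and the mass of $F_u$ outside the strip is at most $4\sigma^2/u^2$. With \eqref{tv} we obtain
\[
\PP(Z\ge u)\le6\sigma^2/u^2+\mathsf C\rho u/\sigma.
\]
Take $u=10\sigma$.
\end{proof}

\section{The conditional entropy of the maximum}\label{entropy}

We follow the entropy of $M$ given $\G_B$ as the interval $B$ grows. The proof has three steps.
\begin{itemize}
\item The total information about the position of $\gamma$ in a layer is $O(d\log n)$. On average, only $O(d)$ of it is gained at each scale.
\item At such a scale, the energy of a block cannot fluctuate much more than the slack of the block.
\item If the entropy of $M$ hardly grew at this scale, Lemmas \ref{corr} and \ref{ridge} would produce a block whose energy does fluctuate much more than its slack.
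\end{itemize}

Fix integers $a\ge1$ and $r\ge r_0$ with $a+4r\le n$. We use four consecutive blocks and four times:
\[
B_j=(a+jr,\,a+(j+1)r]\quad(0\le j\le3),\qquad s=a,\quad t=a+r,\quad s'=a+2r,\quad t'=a+3r .
\]
Thus $B_1=(t,s']$, and $B_3$ lies after $t'$.

Let $\F_l$ be generated by all the labels and by the weights in the first $l$ layers. For $k\le l\le n$ set
\[
p_{k,l}=\PP(\gamma^k=\pi\mid\F_l)\big|_{\pi=\gamma^k},\qquad H(k,l)=-\E(\log p_{k,l}).
\]
The quantity $H(k,l)$ is the Shannon entropy of $\gamma^k$ given $\F_l$. It is nondecreasing in $k$ and nonincreasing in $l$. By Lemma \ref{layers},
\begin{equation}\label{budget}
0\le H(k,l)\le\log W\le3d\log n .
\end{equation}
We define
\[
L=L(a,r)=2+H(a,a+r)+H(a+2r,a+3r)-2H(a,a+4r)\ \ge2 .
\]

\begin{lemma}\label{info}
The variable $\Lambda=\log p_{s',t'}-\log p_{s,t}$ satisfies $\E(|\Lambda|)\le L$.
\end{lemma}

\begin{proof}
Since $\gamma^{s'}$ determines $\gamma^s$, we have $p_{s',t'}\le p_{s,t'}$. Hence
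\[
\E\big(|\log p_{s',t'}-\log p_{s,t'}|\big)=H(s',t')-H(s,t').
\]
Conditioning on $\F_{t'}$ and summing over the values of $\gamma^s$ gives $\E(p_{s,t}/p_{s,t'})\le1$. So the positive part of $\log(p_{s,t}/p_{s,t'})$ has mean at most $1$, and
\[
\E\big(|\log p_{s,t'}-\log p_{s,t}|\big)\le H(s,t)-H(s,t')+2.
\]
Add the two bounds and use $H(s,t')\ge H(a,a+4r)$.
\end{proof}

The next proposition is the central estimate. If the slack of $B_1$ is small, lowering the energy of $B_1$ lowers $p_{s',t'}$ quickly. It does not change $p_{s,t}$. By Lemma \ref{info}, this energy cannot then have a wide range.

\begin{proposition}\label{range}
Let $\delta\in(0,1)$, and let $\tau$ be the standard deviation of $w(B_1)$ given $\G_{B_1\cup B_3}$. For $n$ large enough, uniformly in $a$ and $r$,
\[
\PP\Big(Y_{B_1}<\frac{\delta^3}{4L}\,\tau\Big)\le4\delta.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the effect of lowering a block.} Fix the labels and a possible value $\pi$ of $\gamma^{s'}$. Fix all weights in the first $t'$ layers, except the vector $y$ of weights at the marks of $\pi$ with indices in $B_1$. Let $\PP_y$ denote integration over the later layers. Set $p(y)=\PP_y(\gamma^{s'}=\pi)$ and, when $p(y)>0$,
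\[
\Psi_y(u)=\PP_y(Y_{B_1}<u\mid\gamma^{s'}=\pi),\qquad
\varepsilon(y)=\frac{\PP_y(\pi\text{ is not optimal between its endpoints})}{p(y)} .
\]
We discard the null set of data for which ties have positive probability.

Suppose that $\tilde y(J)\le y(J)$ for every final segment $J$ of $B_1$, and that $\tilde y(B_1)=y(B_1)-u$. We claim that
\begin{equation}\label{lower}
p(\tilde y)\le p(y)\big(1-\Psi_y(u)+\varepsilon(y)\big).
\end{equation}
Use the same later weights for $y$ and $\tilde y$. Suppose that an admissible extension $\hat\pi$ of $\pi$ is optimal for $\tilde y$, and that $\pi$ is optimal between its endpoints for $y$. We check the constraints \eqref{constraints} for $\hat\pi$ and $y$. The numbers $A_I$ are the same for $y$ and $\tilde y$.
\begin{itemize}
\item If $I$ does not meet $B_1$, its sum is unchanged.
\item If $s'\in I$, then $I\cap B_1$ is a final segment of $B_1$. The sum is at least as large for $y$ as for $\tilde y$, and it is larger by $u$ when $I\supset B_1$.
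\item Otherwise $I$ ends before $s'$. Its detours have both ends on $\pi$, so they do not improve $\pi$.
\end{itemize}
Hence $\hat\pi$ is optimal for $y$, with $Y_{B_1}\ge u$. This proves \eqref{lower}.

Write $\Psi$ and $\varepsilon$ for the values at the actual environment, with $\pi=\gamma^{s'}$. Then $p(y)=p_{s',t'}$ and $\Psi(u)=\PP(Y_{B_1}<u\mid\F_{t'},\gamma^{s'})$. Also,
\[
\E(\varepsilon)=\E\Big(\sum_{\pi}\PP(\pi\text{ is not optimal between its endpoints}\mid\F_{t'})\Big),
\]
where the sum is over the paths with $\PP(\gamma^{s'}=\pi\mid\F_{t'})>0$. There are at most $W$ of these. Each is optimal between its endpoints within the first $t'$ layers. On $\mathcal R$, it is then optimal without restriction, by Lemma \ref{layers}(i). Therefore
\begin{equation}\label{eps}
\E(\varepsilon)\le W\,\PP(\mathcal R^c)\le\delta^2 .
\end{equation}

\emph{Step 2: integration over the energy of the block.} Set
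\[
\alpha=\frac{\delta^3}{4L},\qquad K=1+\frac L\delta\le\frac{2L}\delta,\qquad G=\mathbf 1_{\{|\Lambda|\le K-1\}},\qquad \theta(x)=\min\big((x+K)_+,2K\big).
\]
Condition on $\G_{B_1\cup B_3}$. This fixes $\tau$, $p_{s,t}$ and the data of Step 1. The variables $\Lambda$, $G$, $\Psi$ and $\varepsilon$ become functions of $y=(w_i)_{i\in B_1}$, because $B_3$ lies after $t'$.

Let $u=\alpha\tau$, and let $f$ be the conditional density of $X=w(B_1)$. Put $\lambda(x)=\E(\theta(\Lambda)\mid X=x)$ in the interior of the range of $X$, and $\lambda(x)=0$ elsewhere. We claim that, for almost every $x$ in this range,
\begin{equation}\label{step}
\lambda(x)-\lambda(x-u)\ge\E\big(G\Psi(u)-\varepsilon\mid X=x\big).
\end{equation}
If $x-u$ is not interior to the range, this follows from $\theta(\Lambda)\ge G$. Otherwise, use the coupling \eqref{mono1} for the polytope of $B_1\cup B_3$. By \eqref{lower} and $\log(1+x)\le x$,
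\[
\Lambda(\tilde y)\le\Lambda(y)-\Psi_y(u)+\varepsilon(y).
\]
The function $\theta$ is nondecreasing and $1$-Lipschitz, and has slope $1$ on $[-K,K]$. Since $0\le\Psi_y(u)\le1$, it follows that
\[
\theta(\Lambda(y))-\theta(\Lambda(\tilde y))\ge G(y)\Psi_y(u)-\varepsilon(y).
\]
Taking expectations proves \eqref{step}.

Now integrate \eqref{step} against $f$. By \eqref{shift} and $\|f\|_\infty\le1/\tau$, the left side gives
\[
\int\big(f(x)-f(x+u)\big)\lambda(x)\,dx\le2Ku/\tau=2K\alpha\le\delta^2 .
\]
Removing the conditioning and using \eqref{eps}, we obtain $\E(G\Psi(\alpha\tau))\le2\delta^2$.

\emph{Step 3: conclusion.} By Markov's inequality and Lemma \ref{info},
\[
\PP\big(\Psi(\alpha\tau)>\delta\big)\le\PP(G=0)+2\delta\le3\delta .
\]
Let $u^*=\sup\{u\ge0:\Psi(u)\le\delta\}\in[0,\infty]$. This variable is measurable with respect to $(\F_{t'},\gamma^{s'})$, and $\Psi$ is left-continuous. Hence $\PP(Y_{B_1}<u^*)\le\delta$. On the event $\{\Psi(\alpha\tau)\le\delta\}$ we have $\alpha\tau\le u^*$, and the proposition follows.
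\end{proof}

For nonempty $B$, let $\sigma_B$ and $\Ent_B$ be the standard deviation and the differential entropy of the law of $M$ given $\G_B$. This law is log-concave by Lemma \ref{law}. We need a lower bound on the entropy at the smallest scale.

\begin{lemma}\label{base}
There is an event $\mathcal A\in\G$ with $\PP(\mathcal A)\to1$ on which every interval of $r_0$ indices contains an index $i$ with $\E(\Ent_{\{i\}}\mid\G)\ge-C_2$.
\end{lemma}

\begin{proof}
Let $\ell_v=\omega_v^+-\omega_v^-$ and $\xi_v=-\log((\omega_v^+-\omega_v)/\ell_v)$. The $\xi_v$ are independent standard exponential variables. Write $e_i=e_i(\gamma)$. The constraints \eqref{constraints} are lower bounds, so given $\G_{\{i\}}$ the weight $w_i$ is uniform on an interval with right endpoint $\omega^+_{e_i}$. Therefore
\begin{equation}\label{site}
\Ent_{\{i\}}\ge\log(\omega_{e_i}^+-w_i)=\log\ell_{e_i}-\xi_{e_i}.
\end{equation}

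Call a set of $r_0$ sites bad if $\sum\xi_v>Kr_0$ on it, or if at least half of its sites have $\ell_v<1/K$. A fixed set is bad with probability at most
\[
2^{r_0}e^{-Kr_0/2}+2^{r_0}\,\PP(\ell_v<1/K)^{r_0/2}.
\]
At most $e^{Cr_0}$ such sets lie on a path with at most $C_1r_0$ sites that starts in the first $n$ layers. Fix $K$ large. Let $\mathcal B$ be the event that some $r_0$ consecutive marks of $\gamma$ form a bad set. A union bound and Lemma \ref{layers}(ii) give $\PP(\mathcal B)\le2e^{-n^{1/11}}$.

Let $\Xi$ be the sum of the $\xi_v$ over the first $n$ layers. Then $\E(\Xi\mathbf 1_{\mathcal B})\le W\sqrt{2\PP(\mathcal B)}\to0$. So the event
\[
\mathcal A=\big\{\E(\Xi\mathbf 1_{\mathcal B}\mid\G)\le1,\ \PP(\mathcal B\mid\G)<1\big\}
\]
has probability tending to one. The lengths $\ell_{e_i}$ are $\G$-measurable. On $\mathcal A$, every interval $B$ of $r_0$ indices therefore contains at least $r_0/2$ indices with $\ell_{e_i}\ge1/K$, and $\sum_{i\in B}\E(\xi_{e_i}\mid\G)\le Kr_0+1$. One of these indices has $\E(\xi_{e_i}\mid\G)\le2K+2$. We conclude by \eqref{site}.
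\end{proof}

Let $\eta,\kappa\in(0,1)$. We work towards a contradiction under the hypothesis
\begin{equation}\label{hyp}
\PP(\mathcal D)\ge\eta,\qquad\text{where }\ \mathcal D=\mathcal A\cap\{\sigma_{\{1,\dots,n\}}\le n^\kappa\}.
\end{equation}
Set $\QQ=\PP(\cdot\mid\mathcal D)$ and $h(B)=\E_\QQ(\Ent_B)$. As $\mathcal D\in\G$, the conditional laws given $\G_B$ are the same under $\PP$ and $\QQ$.

Conditioning reduces entropy on average, so $\E(\Ent_B\mid\G)$ is nondecreasing in $B$. By \eqref{ent} and Lemma \ref{base}, every set $B$ containing $r_0$ consecutive indices satisfies
\begin{equation}\label{bounds}
-C_2\le h(B)\le\kappa\log n+3/2 .
\end{equation}
For such sets $\Ent_B$ and $\log\sigma_B$ are $\QQ$-integrable, since also $\E_\QQ(\sigma_B^2)\le n^{2\kappa}$. Define
\[
\Delta=\Delta(a,r)=\sum_{j=0}^3\Big(h\big((a,a+4r]\big)-h(B_j)\Big).
\]
Each of the four terms is nonnegative.

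\begin{proposition}\label{growth}
There is a universal constant $\mathsf c_0>0$ such that, under \eqref{hyp} and for $n$ large enough, uniformly in $a$ and $r$,
\[
\Delta(a,r)\ge\frac{\mathsf c_0\,\eta^6}{L(a,r)^2}.
\]
\end{proposition}

\begin{proof}
Since $L\ge2$, we may assume that $\Delta$ is smaller than any chosen universal constant. For $j\in\{0,1\}$, consider the pair $(w(B_j),w(B_3))$ given $\G_{B_j\cup B_3}$. Its density is log-concave, and its sum equals $M$ up to a constant. Let $\rho_j$ be its coefficient \eqref{rho}, and write
\[
\sigma_0=\sigma_{B_0\cup B_3},\qquad\sigma_1=\sigma_{B_1\cup B_3},\qquad\sigma_3=\sigma_{B_3}.
\]
We show that each of the following five statements fails with $\QQ$-probability at most $1/10$.

\smallskip
(a) \emph{$\max(\rho_0,\rho_1)\le\bar\rho$, where $\bar\rho=\mathsf C_1\sqrt\Delta$.} The difference $h(B_j\cup B_3)-h(B_3)$ is the mean conditional mutual information between $M$ and $(w_i)_{i\in B_j}$. It is at least the one between $M$ and $w(B_j)$. The same holds with $B_j$ and $B_3$ exchanged. Lemma \ref{corr} gives
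\[
\E_\QQ(\rho_j^2)\le\mathsf C\big(2h(B_j\cup B_3)-h(B_j)-h(B_3)\big)\le\mathsf C\Delta .
\]
Markov's inequality gives the claim for a suitable universal $\mathsf C_1$. From now on $\Delta\le1$ is so small that $\bar\rho\le1/3$ and that the bound of Lemma \ref{ridge} is at most $1/10$ for $\rho\le\bar\rho$.

\smallskip
(b) \emph{$\sigma_3\le4\sigma_1$.} The law of total variance gives $\E_\QQ(\sigma_3^2/\sigma_j^2)\le1$ for $j\in\{0,1\}$. Apply Markov's inequality with $j=1$.

\smallskip
(c) \emph{$\sigma_0\le e^{30}\sigma_3$.} By \eqref{ent},
\[
\E_\QQ\big(\log(\sigma_0/\sigma_3)\big)\le h(B_0\cup B_3)-h(B_3)+3/2\le5/2.
\]
The negative part of $\log(\sigma_0/\sigma_3)$ is at most $\sigma_3^2/(2\sigma_0^2)$, whose mean is at most $1/2$. So the positive part has mean at most $3$, and Markov's inequality applies.

\smallskip
(d) \emph{If $\rho_0\le\bar\rho$, then $Y_{B_1}<10\sigma_0$.} Condition on $\G_{B_0\cup B_3}$. The labels and the constraints meeting only one of $B_0,B_3$ define two interval polytopes $K,K'$. The constraints meeting both have the form $Z\ge0$ of Lemma \ref{ridge}. Their intervals all contain $B_1$, so $Y_{B_1}\le Z$. That lemma gives the claim.

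\smallskip
(e) \emph{$Y_{B_1}\ge\delta^3\tau/(4L)$, where $\delta=\eta/40$.} This follows from Proposition \ref{range} and $\QQ\le\PP/\eta$.

\smallskip
All five statements hold together with positive probability. On that event, Lemma \ref{corr} gives $\sigma_1\le3\bar\rho\tau$, and so
\[
\frac{\delta^3}{4L}\,\tau\le Y_{B_1}<10\sigma_0\le40e^{30}\sigma_1\le120e^{30}\,\mathsf C_1\sqrt\Delta\;\tau .
\]
Since $0<\tau<\infty$, this proves the proposition.
\end{proof}

It remains to sum over the scales.

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{hyp}. Let $N=\lfloor(\log n)/10\rfloor$ and $r_k=4^kr_0$, so that $r_N\le n^{5/6}$. We denote by $\langle\cdot\rangle$ the average over $a\in\{1,\dots,\lfloor n/2\rfloor\}$.

By \eqref{budget} and \eqref{bounds}, all the values of $H$ and $h$ that occur are $O(\log n)$. Shifting $a$ by at most $r_N$ therefore changes their averages by $O(n^{-1/6}\log n)$. It follows that the sums over the scales telescope:
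\begin{align*}
\sum_{k=0}^{N-1}\langle\Delta(a,r_k)\rangle
&=4\big\langle h((a,a+r_N])-h((a,a+r_0])\big\rangle+o(1)\le4\kappa\log n+C,\\
\sum_{k=0}^{N-1}\langle L(a,r_k)\rangle
&=2N+2\big\langle H(a,a+r_0)-H(a,a+r_N)\big\rangle+o(1)\le70\,dN .
\end{align*}
Proposition \ref{growth} and the convexity of $x\mapsto x^{-2}$ now give
\[
4\kappa\log n+C\ge\frac{\mathsf c_0\,\eta^6N}{(70d)^2}.
\]
Choose $\kappa=2c_*\eta^6/d^2$, with $c_*$ a sufficiently small universal constant. The last inequality is then false for large $n$. Hence \eqref{hyp} fails, and Lemma \ref{base} yields
\[
\PP\big(\sigma_{\{1,\dots,n\}}\le n^\kappa\big)\le\eta+o(1).
\]
On the complementary event, the conditional density of $M$ given $\G$ is at most $n^{-\kappa}$. Consequently
\[
\sup_{x\in\R}\PP\big(x\le M\le x+n^{\kappa/2}\big)\le\eta+o(1)+n^{-\kappa/2}.
\]
No estimate above depends on the target $D$ or $z$, so the theorem is proved.
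\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AR} L. Addario-Berry and B. Reed. Minima in branching random walks. \emph{Ann. Probab.} 37, 2009.
\bibitem{Ai} E. A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41, 2013.
\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 Years of First-Passage Percolation}. American Mathematical Society, 2017.
\bibitem{BC} E. Bates and S. Chatterjee. Fluctuation lower bounds in planar random growth models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem{Be} M. A. Belloum. A generalized model interpolating between the random energy model and the branching random walk. arXiv:2101.09502, 2021.
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43, 2015.
\bibitem{CGMMP} C. Castellano, A. Gabrielli, M. Marsili, M. A. Mu\~noz and L. Pietronero. High dimensional behavior of the Kardar--Parisi--Zhang growth dynamics. \emph{Phys. Rev. E} 58, 1998.
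\bibitem{Ch} S. Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47, 2019.
\bibitem{CM} F. Colaiori and M. A. Moore. Upper critical dimension, dynamic exponent, and scaling functions in the mode-coupling theory for the Kardar--Parisi--Zhang equation. \emph{Phys. Rev. Lett.} 86, 2001.
\bibitem{CD1} J. Cook and B. Derrida. Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation. \emph{J. Phys. A} 23, 1990.
\bibitem{CD2} J. Cook and B. Derrida. Finite-size effects in random energy models and in the problem of polymers in a random medium. \emph{J. Stat. Phys.} 63, 1991.
\bibitem{DHHX} M. Damron, J. Hanson, C. Houdr\'e and C. Xu. Lower bounds for fluctuations in first-passage percolation for general distributions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe. Subdiffusive concentration in first-passage percolation. \emph{Electron. J. Probab.} 19, 2014.
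\bibitem{De} B. Derrida. Random-energy model: an exactly solvable model of disordered systems. \emph{Phys. Rev. B} 24, 1981.
\bibitem{DG} B. Derrida and R. B. Griffiths. Directed polymers on disordered hierarchical lattices. \emph{Europhys. Lett.} 8, 1989.
\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51, 1988.
\bibitem{Ho} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180, 2014.
\bibitem{Jo} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.
\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{Ke} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{KiS} A. K. H. Kim and R. J. Samworth. Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.} 44, 2016.
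\bibitem{KS} N. Kistler and M. A. Schmidt. From Derrida's random energy model to branching random walks: from 1 to 3. \emph{Electron. Commun. Probab.} 20, 2015.
\bibitem{LK} M. L\"assig and H. Kinzelbach. Upper critical dimension of the Kardar--Parisi--Zhang equation. \emph{Phys. Rev. Lett.} 78, 1997.
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
\bibitem{Ma} T. Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30, 2017.
\bibitem{MPPR} E. Marinari, A. Pagnani, G. Parisi and Z. R\'acz. Width distributions and the upper critical dimension of Kardar--Parisi--Zhang interfaces. \emph{Phys. Rev. E} 65, 2002.
\bibitem{Na} S. Nakajima. Divergence of non-random fluctuation in first passage percolation. \emph{Electron. Commun. Probab.} 24, 2019.
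\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem{PP} R. Pemantle and Y. Peres. Planar first-passage percolation times are not tight. In \emph{Probability and Phase Transition}. Kluwer, 1994.
\bibitem{Pr} C. J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
\bibitem{Sh} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
\bibitem{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60, 1990.
\end{thebibliography}

\end{document}
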